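\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper,margin=2.8cm]{geometry}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\area}{\mathsf{area}}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Random dynamics on real analytic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
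We prove that for a finitely supported symmetric random walk by area preserving real analytic diffeomorphisms of a closed surface, every ergodic stationary measure is invariant or is carried by finitely many disjoint analytic circles. No assumption is made on the group or on the dynamics. This extends the stiffness theorem of Cantat and Dujardin from algebraic to analytic maps, and settles, for these walks, the exceptional case in the trichotomy of Brown and Rodriguez Hertz. The statement is false for $C^\infty$ maps. For locally discrete groups containing a free group, we deduce a classification of all stationary measures.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Random dynamical systems}
The following setting is fixed throughout the paper, except in Example~\ref{eg:smooth}.
\begin{itemize}
\item $M$ is a closed connected real analytic surface, and $\area$ is a probability measure on $M$ with a smooth positive density.
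\item $\Gamma$ is a group of real analytic diffeomorphisms of $M$ preserving $\area$.
\item $\nu$ is a probability measure on $\Gamma$ whose support $S$ is finite and generates $\Gamma$ as a semigroup.
\end{itemize}
A probability measure $\mu$ on $M$ is \textbf{stationary} if $\sum_f\nu(f)f_*\mu=\mu$, and \textbf{invariant} if $f_*\mu=\mu$ for all $f\in\Gamma$. Stationary measures describe the possible statistics of random orbits, and one would like to list the ergodic ones. The first question, raised by Furstenberg \cite{Fu} under the name of \textbf{stiffness}, is whether they are all invariant.

We say that $\nu$ is \textbf{centered} if $\sum_f\nu(f)\chi(f)=0$ for every homomorphism $\chi\colon\Gamma\to\R$. Symmetric measures are centered. If the abelianization of $\Gamma$ is finite, every $\nu$ is centered.

\subsection{Stiffness}
For non-elementary subgroups of $\mathsf{SL}_2(\Z)$ acting on the torus, stiffness is due to Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM} and to Benoist and Quint \cite{BQ}. The basic non-linear result is that of Brown and Rodriguez Hertz \cite{BRH}. An ergodic stationary measure $\mu$ has two Lyapunov exponents $\pm\lambda$, with $\lambda=\lambda(\mu)\geq0$. When $\lambda=0$ it is invariant. When $\lambda>0$, they prove that $\mu$ is finitely supported, or is a normalized restriction of $\area$, or else that its stable directions are \textbf{non-random}: they depend on the point of $M$, but not on the sequence of maps applied to it.

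The last case is the obstacle to stiffness, and it has been dealt with in two ways. One may exclude it by a hypothesis, typically uniform expansion; see Chung \cite{Ch} and, in any dimension, Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFRH} and B\'enard and Zhang \cite{BZ}. Or one may use an algebraic structure. Cantat and Dujardin \cite{CD} prove that for a symmetric walk by area preserving automorphisms of a real projective surface, an ergodic stationary measure is invariant or lies on an invariant algebraic curve. Their proof attaches a closed positive current, hence a cohomology class, to each complex stable manifold. Related results in algebraic settings are obtained in \cite{CDM,Ro,Ne}.

Cantat and Dujardin ask what remains of their results for real analytic maps, and they point out that both the global and the local part of their argument break down in that category. We show that the stiffness theorem holds there in full.

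\subsection{Main results: stiffness and classification}

\begin{mthm}\label{thm:A}
If $\nu$ is centered, every ergodic stationary measure is invariant or is carried by a finite union of immersed analytic curves permuted by $\Gamma$.

If $\nu$ is symmetric, every ergodic stationary measure is invariant or is carried by a finite union of pairwise disjoint embedded analytic circles permuted by $\Gamma$.
\end{mthm}

Thus a symmetric walk with no invariant family of circles is stiff. The theorem is sharp in three respects, as we show in Section~\ref{sec:examples}: the circles do occur, the conclusion fails for non-centered walks, and it fails for symmetric walks by $C^\infty$ diffeomorphisms.

Theorem~\ref{thm:A} comes from an analysis of the exceptional case of \cite{BRH}, valid for all $\nu$.

\begin{mthm}\label{thm:B}
Let $\mu$ be an ergodic stationary measure with $\lambda>0$ and non-random stable directions. Assume that $\mu$ is invariant, or that it gives no mass to analytic arcs. Then there is a homomorphism $\chi\colon\Gamma\to\R$ such that
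\[
\sum_f\nu(f)\chi(f)=-\lambda .
\]
\end{mthm}

To classify stationary measures it then remains to understand vanishing exponents. As in the theory of circle diffeomorphisms (see \cite{De}), call $\Gamma$ \textbf{locally discrete} if it contains no sequence of non-trivial elements which, in some analytic chart, extend holomorphically to a fixed complex ball with real center and converge uniformly to the identity on that ball.

\begin{mthm}\label{thm:C}
If $\nu$ is symmetric, each ergodic stationary measure $\mu$ is of exactly one of the following types:
\begin{enumerate}[\em (a)]
\item $\mu$ is the uniform measure on a finite orbit;
\item $\mu$ is not invariant, and is carried by finitely many pairwise disjoint embedded analytic circles permuted by $\Gamma$;
\item $\mu$ is the normalized restriction of $\area$ to an invariant set, and $\lambda(\mu)>0$;
\item $\mu$ is invariant and atomless, and $\lambda(\mu)=0$.
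\end{enumerate}
If $\Gamma$ is locally discrete and contains a non-Abelian free group, then $\lambda(\mu)>0$ for every ergodic stationary measure, so type \emph{(d)} does not occur.
\end{mthm}

Recall that $\nu$ is \textbf{uniformly expanding} if, for some $n$, the average of $\log\norm{D\gamma(v)}$ with respect to $\nu^{*n}$ is at least $1$ for every unit tangent vector $v$.

\begin{mcor}\label{cor:D}
Assume that $\Gamma$ is locally discrete, contains a non-Abelian free group, and preserves no non-empty finite union of disjoint embedded analytic circles. Then every symmetric $\nu$ is uniformly expanding. Consequently $\area$ is ergodic, all other ergodic stationary measures are finitely supported, and every $\Gamma$-orbit is finite or dense.
\end{mcor}

The equidistribution theorems of \cite{Ch,BZ} therefore apply to these groups.

\subsection{Some ingredients of the proofs}
Let $\mu$ be as in Theorem~\ref{thm:B}, and not invariant. Each stable manifold has a parametrization by $\R$ in which the dynamics is linear; a priori it depends on the random sequence. The proof has three steps.

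First, the non-invariance of $\mu$ cannot be detected by functions that are constant, or asymptotically constant, along stable manifolds. This follows from a short entropy computation. It is a form of the invariance principle, close in spirit to \cite{AV} and \cite[\S11]{BRH}.

Second, the stable manifolds are non-random, \emph{together with their parametrizations}. The reason is that the parametrization can be read from the width of the strip between two nearby stable manifolds. This is a measurable version of the classical affine structure on the leaves of a Lagrangian foliation. The same estimate replaces the complex intersection argument of \cite[\S9]{CD}.

The third step takes the place of currents and cohomology. We rescale each parametrization so that it becomes exactly $T$-Lipschitz on $[-1,1]$, a normalization reminiscent of Brody's lemma \cite{Br}. In this gauge, the logarithmic derivative of the action along stable manifolds is a cocycle which is bounded independently of $T$, and which becomes constant along stable manifolds as $T\to\infty$. By the first step, its averages converge along a subsequence to a homomorphism.

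For Theorem~\ref{thm:C} we add a pigeonhole argument of the kind used in \cite{HKR} for the Burnside problem, and the iterated commutators of Ghys \cite{Gh}.

\subsection{Organization of the article}
Section~\ref{sec:glossary} collects the known results that we use, and Section~\ref{sec:curves} treats measures on curves. The three steps above occupy Sections~\ref{sec:averaging}, \ref{sec:nonrandom} and~\ref{sec:stiffness}. Theorem~\ref{thm:C} and Corollary~\ref{cor:D} are proved in Section~\ref{sec:rigidity}, and the examples are in Section~\ref{sec:examples}.

\subsection{Further comments}
\begin{enumerate}[--]
\item For automorphisms of projective surfaces, \cite{CD} says in addition that the exceptional curves are algebraic. We do not discuss this point.
\item We do not classify the measures of type (d), and we do not treat maps that preserve no area.
\item Deroin and Kleptsyn \cite{DK} use symmetry to constrain the transverse exponent of a compact lamination. Our laminations are only measurable, and the method is different.
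\end{enumerate}

\subsection{Conventions}
We fix a smooth Riemannian metric whose area measure is $\area$. The area of the parallelogram spanned by two tangent vectors is written $\abs{v\wedge v'}$. An \textbf{analytic arc} is a connected embedded real analytic submanifold of dimension $1$, not necessarily closed. The notation $a\lesssim b$ means $a\leq Cb$, where $C$ is independent of the asymptotic parameters at hand.

\section{Glossary of random dynamics}\label{sec:glossary}

\subsection{Skew products}
Let $\mu$ be an ergodic stationary measure. Since $\nu(f)f_*\mu\leq\mu$ and $S$ generates $\Gamma$ as a semigroup, $\Gamma$ preserves the class of $\mu$. If $\mu$ has an atom, then its atoms of maximal mass form a finite invariant set, and $\mu$ is the uniform measure on a finite orbit.

Set $X=S^\Z\times M$ and $X_+=S^\N\times M$, and let $\pi\colon X\to X_+$ be the projection. For $z=((f_i)_{i\in\Z},x)\in X$, we call $\omega=(f_i)_{i\geq0}$ the \textbf{future} of $z$, and put $f^n_\omega=f_{n-1}\circ\cdots\circ f_0$. The skew product $F\colon X\to X$ shifts the sequence and maps $x$ to $f_0(x)$. We write $x_n$ for the $M$-coordinate of $F^nz$.

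There is a unique $F$-invariant probability measure $m$ with $\pi_*m=m_+:=\nu^\N\times\mu$, and it is ergodic (see \cite[Chap.~I]{LQ}). Under $m$, the $f_i$ are independent with law $\nu$, and $x_n$ has law $\mu$ and is independent of $(f_i)_{i\geq n}$. We shall use twice the following consequence of the ergodic theorem and recurrence: if $\varphi$ is a finite measurable function on $X$ and $\varphi\circ F-\varphi$ is integrable, then
\begin{equation}\label{eq:cob}
\int(\varphi\circ F-\varphi)\,dm=0 .
\end{equation}

\subsection{Lyapunov exponents}
The first result we need is the invariance principle.

\begin{thm}[\cite{Ba,Cr}, see also \cite{AV}]\label{thm:IP}
For a finitely supported random walk by smooth diffeomorphisms of a closed manifold, an ergodic stationary measure whose Lyapunov exponents are all non-negative is invariant.
\end{thm}

In our setting the exponents of $\mu$ are $\lambda$ and $-\lambda$. If $\lambda>0$, the Oseledets theorem provides for $m_+$-almost every $(\omega,x)$ a stable line $E^s(\omega,x)\subset T_xM$. The stable directions are \textbf{non-random} if there is a measurable line field $E$ on $M$ with $E^s(\omega,x)=E(x)$ almost everywhere. In that case $E$ is $\Gamma$-invariant.

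\begin{thm}[{\cite[Thm.~3.4]{BRH}}]\label{thm:BRH}
If $\lambda>0$, then $\mu$ is finitely supported, or its stable directions are non-random, or it is invariant and equal to the normalized restriction of $\area$ to a set of positive area.
\end{thm}

\subsection{Stable manifolds}
Assume that $\lambda>0$, and set $\e=\lambda/100$. The stable manifold of $z\in X$ is
\[
W(z)=W(\omega,x)=\Big\{y\in M\;;\ \limsup_{n\to\infty}\tfrac1n\log\dist(f^n_\omega y,f^n_\omega x)<0\Big\}.
\]

\begin{pro}\label{pro:pesin}
There are an $F$-invariant set of full measure, whose points are called \emph{regular}, and a measurable function $\ell\colon X\to[1,\infty)$ with $\ell\circ F^{\pm1}\leq e^\e\ell$, such that the following holds for every regular $z$.
\begin{enumerate}[\em (1)]
\item $W(z)$ is the image of an injective analytic immersion $\psi_z=\psi_{\omega,x}\colon\R\to M$, which depends measurably on $(\omega,x)$. One has $\psi_z(0)=x$, the vector $\psi_z'(0)$ is a unit vector in $E^s(\omega,x)$, and
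\[
f^n_\omega\circ\psi_z(t)=\psi_{F^nz}(\pm e^{c_n(z)}t),\qquad c_n(z):=\log\norm{Df^n_\omega(\psi_z'(0))}.
\]
\item If $z'$ is regular, has the same future as $z$, and its $M$-coordinate lies in $W(z)$, then $\psi_z^{-1}\circ\psi_{z'}$ is an affine map of $\R$.
\item $e^{c_n(z)}\leq\ell(z)e^{-(\lambda-\e)n}$ for $n\geq0$. For $\abs t\leq1/\ell(z)$, the speed of $\psi_z$ lies in $[1/2,2]$ and its derivatives of order at most $5$, in a fixed finite atlas, are bounded by $\ell(z)$.
\item Let $B_n(z)$ be the set of $y\in M$ with $\dist(f^j_\omega y,x_j)\leq1/\ell(F^jz)$ for $0\leq j<n$. Then $\bigcap_nB_n(z)\subset W(z)$, and for $p,q\in B_n(z)$,
\[
\dist(f^n_\omega p,f^n_\omega q)\leq\ell(z)e^{(\lambda+\e)n}\dist(p,q).
\]
\end{enumerate}
\end{pro}

This is standard Pesin theory. Assertion (4) is read in Lyapunov charts (see \cite[\S2]{LY}, \cite{LQ} and \cite[\S6]{BRH}), and the maps $\psi_z$ are the affine parameters of \cite[Prop.~3.1]{KK} and \cite[\S6]{BRH}. To get a single function $\ell$, one starts from charts with a much smaller $\e$ and takes a large multiple of a power of their size function.

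Let us recall why $\psi_z$ is analytic. Build the Lyapunov charts from a finite analytic atlas by affine changes of coordinates. Since $S$ is finite, the dynamics in these charts extends holomorphically to bidisks of slowly varying radius, on which it is $C^1$-close to its linear part. The graph transform then produces the local stable manifolds as holomorphic disks. On these disks the dynamics is a sequence of holomorphic contractions fixing the origin, and the Koenigs limit converges uniformly on a disk of slowly varying radius. Its inverse gives $\psi_z$ near $0$. The Cauchy estimates give the bounds on derivatives in (3), and the relation in (1) extends $\psi_z$ analytically to $\R$.

A point of $X_+$ is regular if it has a regular lift. A \textbf{Pesin set} with constant $\ell_0$ is a compact set $\Lambda\subset X_+$ such that each of its points has a regular lift with $\ell\leq\ell_0$, and such that $\psi_{\omega,x}$ depends continuously on $(\omega,x)\in\Lambda$ in $C^1([-1/\ell_0,1/\ell_0],M)$. By Lusin's theorem, an increasing sequence of Pesin sets exhausts $X_+$ up to a null set. We write $\Lambda_\omega=\{x\;;\ (\omega,x)\in\Lambda\}$.

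\section{Invariant analytic curves}\label{sec:curves}

\begin{pro}\label{pro:curves}
Let $\mu$ be an atomless ergodic stationary measure giving positive mass to an analytic arc. Then $\mu$ is carried by finitely many immersed analytic curves permuted by $\Gamma$. If $\nu$ is symmetric and $\mu$ is not invariant, these curves are pairwise disjoint embedded circles.
\end{pro}

\begin{proof}
Let $\mathcal G$ be the space of germs of analytic arcs in $M$, with its sheaf topology, and let $\iota\colon\mathcal G\to M$ send a germ to its base point. Two distinct germs at the same point have representatives that meet only at this point. So $\mathcal G$ is a Hausdorff analytic manifold of dimension $1$, and $\iota$ is an immersion. Each component of $\mathcal G$ inherits a Riemannian metric, hence is a line or a circle. For the same reason, the pairs $s\neq s'$ with $\iota(s)=\iota(s')$ form a closed discrete subset of $\mathcal G\times\mathcal G$. In particular $\iota$ is injective on each component outside a countable set, and the images of two components meet in a countable set.

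Since $\mu$ is atomless, the masses $\mu(\iota C)$ of the components $C$ have sum at most $1$, and one of them is positive. So finitely many components have maximal mass. By stationarity they are permuted by $\Gamma$. Let $Y$ be the union of one $\Gamma$-orbit of such components. By ergodicity $\mu(\iota Y)=1$, which is the first assertion. We regard $\mu$ as a stationary measure on $Y$.

Let now $\nu$ be symmetric, and suppose that $\iota(Y)$ is not a disjoint union of embedded circles. Then either the components of $Y$ are lines, or they are circles and $\iota|_Y$ is not injective. In the second case the multiple points form a finite invariant set that meets every component, and we remove it. In both cases $Y$ is now a finite union of open intervals, and we prove that $\mu$ is invariant. The argument is in the spirit of \cite{DKNP}.

Let $\hat Y$ be the set of open half-lines of these intervals. It is a double cover of $Y$, and the balanced lift $\hat\mu$ of $\mu$ is stationary. Set $\varphi(J)=\mu(J)$ for $J\in\hat Y$. By symmetry and stationarity, $\sum_f\nu(f)\varphi(fJ)=\varphi(J)$. Therefore
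\[
\sum_f\nu(f)\int(\varphi\circ f-\varphi)^2\,d\hat\mu=\int\varphi^2\,d\hat\mu-2\int\varphi^2\,d\hat\mu+\int\varphi^2\,d\hat\mu=0 .
\]
So for $f\in S$, the distribution functions of $\mu$ and $f^{-1}_*\mu$ agree $\mu$-almost everywhere on each interval. These two measures are atomless and have the same support, hence they are equal.
\end{proof}

\section{Averaging along stable manifolds}\label{sec:averaging}

In this section $\mu$ is an ergodic stationary measure with $\lambda>0$. For a partition $P$ of $X$ we write $P_a^b=\bigvee_{i=a}^bF^{-i}P$. We denote by $A$ the finite partition given by the value of $f_0$, and by $I(\alpha;\beta)=H(\alpha)-H(\alpha|\beta)$ the mutual information with respect to $m$.

\subsection{A partition with finite entropy}
The following construction is due to Ma\~n\'e \cite{Ma}.

\begin{lem}\label{lem:mane}
There is a countable partition $P$ of $X$, with finite entropy and finer than $A$, such that $\zeta:=P_0^\infty$ has the following property. For almost every $z$, each point of the atom $\zeta(z)$ has the same future as $z$, and its $M$-coordinate lies in $W(z)$.
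\end{lem}

\begin{proof}
Let $e^K>1$ be a Lipschitz constant for the elements of $S$. Choose $\ell_0$ such that $Z=\{\ell\leq\ell_0\}$ has positive measure, and let $N$ be the first return time to $Z$. It is integrable on $Z$ by Kac's lemma. For $j\geq1$, take a partition $Q_j$ of $M$ into $O(e^{2(K+\e)j})$ sets of diameter at most $\ell_0^{-1}e^{-(K+\e)j}$. Let $P$ record the value of $f_0$, whether $z\in Z$, and if so the integer $j=N(z)$ and the element of $Q_j$ containing $x$. Since $N$ is integrable and $\log\#Q_j=O(j)$, the entropy of $P$ is finite.

Let $z'\in\zeta(z)$. It has the same future as $z$. If $F^iz\in Z$ and $0\leq k<j=N(F^iz)$, then
\[
\dist(x_{i+k},x'_{i+k})\leq e^{Kk}\ell_0^{-1}e^{-(K+\e)j}\leq\ell_0^{-1}e^{-\e k}\leq1/\ell(F^{i+k}z).
\]
This covers all times after the first visit of $z$ to $Z$, and we conclude with Proposition~\ref{pro:pesin}(4).
\end{proof}

Set $h=H(P|F^{-1}\zeta)=\lim_n\frac1nH(P_0^{n-1})$.

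\begin{lem}\label{lem:info}
Let $\eta$ be a measurable partition such that $\eta=P\vee F^{-1}\eta$ and $H(P|F^{-1}\eta)=h$. Put $\eta_k=A_0^{k-1}\vee F^{-k}\eta$. Then for every $n\geq1$,
\[
\lim_{k\to\infty}I(A_{-n}^{-1};\eta_k)=0 .
\]
\end{lem}

\begin{proof}
The partitions $\eta_k$ become coarser as $k$ grows, and $\eta_0=\eta$. So $a_k=I(FA;\eta_k)$ is non-negative and non-increasing. The $f_i$ are independent and $A_{-i}^{-1}\vee\eta_k=F^i\eta_{k+i}$, so the chain rule gives
\[
I(A_{-n}^{-1};\eta_k)=a_k+\dots+a_{k+n-1}.
\]
The chain rule also gives $H(P_{-n}^{-1}|\eta)=nH(P|F^{-1}\eta)=nh$. Taking $k=0$, we obtain
\[
a_0+\dots+a_{n-1}\leq I(P_{-n}^{-1};\eta)=H(P_0^{n-1})-nh=o(n).
\]
Hence $a_k\to0$.
\end{proof}

\subsection{Two consequences}
The first one says that $\mu$ is invariant when tested on functions that are almost constant along stable manifolds.

\begin{pro}\label{pro:averaging}
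Let $(\varphi_T)_{T\geq1}$ be a uniformly bounded sequence of measurable functions on $M$. Assume that there is a set $Y\subset X_+$ of full measure such that $\varphi_T(x)-\varphi_T(y)\to0$ as $T\to\infty$, whenever $(\omega,x)$ and $(\omega,y)$ are in $Y$ and $y\in W(\omega,x)$. Then for every $\gamma\in\Gamma$,
\[
\lim_{T\to\infty}\left(\int\varphi_T\circ\gamma\,d\mu-\int\varphi_T\,d\mu\right)=0 .
\]
\end{pro}

\begin{proof}
We may assume that $\abs{\varphi_T}\leq1$, and we view $\varphi_T$ as a function on $X$. Write $\gamma=g_1\circ\cdots\circ g_n$ with $g_i\in S$. Let $U$ be the event $\{f_{-1}=g_1,\dots,f_{-n}=g_n\}$, and set $\rho=\mathbf 1_U/m(U)-1$. Conditionally on $U$, the law of $x$ is $\gamma_*\mu$. So the quantity to be estimated is $\int\varphi_T\rho\,dm$. With $\zeta_k=A_0^{k-1}\vee F^{-k}\zeta$,
\[
\abs{\int\varphi_T\rho\,dm}\leq\norm\rho_\infty\norm{\varphi_T-\mathbb E(\varphi_T|\zeta_k)}_1+\norm{\mathbb E(\rho|\zeta_k)}_1 .
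\]
By Lemma~\ref{lem:mane}, almost every atom of $\zeta_k$ projects under $\pi$ into a set $\{\omega\}\times W(\omega,x)$. Hence for fixed $k$, the first term tends to $0$ as $T\to\infty$, by dominated convergence. The second term does not depend on $T$. It tends to $0$ as $k\to\infty$, by Lemma~\ref{lem:info} for $\eta=\zeta$ and Pinsker's inequality.
\end{proof}

The second consequence is a variant of \cite[Prop.~11.1]{BRH}.

\begin{pro}\label{pro:accumulation}
Assume that $\mu$ is not invariant, and let $B\subset X_+$ be measurable. For almost every $(\omega,x)\in B$, there is a sequence of non-zero real numbers $t_i\to0$ such that $(\omega,\psi_{\omega,x}(t_i))\in B$.
\end{pro}

\begin{proof}
Let $\zeta'$ be the join of $\zeta$ with the partition into fibers of $\pi$. A point of $X_+$ is determined by $f_0$ and its image under the one-sided skew product, so $\zeta'=P\vee F^{-1}\zeta'$. Denote by $m_z^\eta$ the conditional measure on the atom $\eta(z)$, and set
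\[
p(z)=m^\zeta_z(\zeta'(z)),\qquad q(z)=m_z^{F^{-1}\zeta}(P(z)),\qquad q'(z)=m_z^{F^{-1}\zeta'}(P(z)).
\]
The functions $q$ and $q'$ are positive, with integrable logarithms. We compute the mass of $\zeta'(z)$ for $m_z^{F^{-1}\zeta}$ in two ways, by conditioning on $\zeta$ or on $F^{-1}\zeta'$. This gives
\[
q(z)\,p(z)=p(Fz)\,q'(z).
\]
So the set $\{p>0\}$ is invariant. Suppose that it has full measure. By \eqref{eq:cob}, $\log q$ and $\log q'$ have the same integral, that is, $H(P|F^{-1}\zeta')=h$. Lemma~\ref{lem:info} then applies to $\eta=\zeta'$. Each $\eta_k$ determines $x$, so $f_{-1}$ and $x$ are independent. This means that $f_*\mu=\mu$ for all $f\in S$, contrary to our assumption.

Thus $p=0$ almost everywhere. The measures $\pi_*m_z^\zeta$ are then atomless, and each of them is carried by a set $\{\omega\}\times W(z)$. We may assume that $B$ is a Borel set of regular points. The points of $B$ where the conclusion fails form a coanalytic, hence measurable, set. By Proposition~\ref{pro:pesin}(2), it meets each $\{\omega\}\times W(z)$ in the set of isolated points of a subset of $\R$, which is countable. So it has measure zero.
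\end{proof}

\section{Non-random stable manifolds}\label{sec:nonrandom}

We still assume that $\mu$ is ergodic with $\lambda>0$.

\subsection{The width of a stable strip}
Fix a Pesin set $\Lambda$ with constant $\ell_0$, a point $(\omega,x)\in\Lambda$, and analytic coordinates $(u,v)$ centered at $x$ in which $E^s(\omega,x)$ is the $u$-axis. Set $t_0=1/(4\ell_0^2)$, and let $J$ be a small compact interval centered at $0$. For $y\in\Lambda_\omega$ close to $x$, the arc $\psi_{\omega,y}([-t_0,t_0])$ contains the graph $v=g_y(u)$ of an analytic function on $J$, passing through $y$. These functions are uniformly bounded in $C^5(J)$, and $g_y\to g_x$ uniformly as $y\to x$. Define a smooth positive function $w$ on $J$ by
\begin{equation}\label{eq:w}
w(u)=\abs{\psi_{\omega,x}'(t)\wedge\partial_v},\qquad\text{where }\ \psi_{\omega,x}(t)=(u,g_x(u)).
\end{equation}

The next lemma is a quantitative form of the classical differentiability of stable holonomies on surfaces.

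\begin{lem}\label{lem:width}
For $y\in\Lambda_\omega$ close to $x$, put $g=g_y-g_x$ and $\delta=\max_J\abs g$. Then for all $u\in J$,
\[
\big|\,w(u)\abs{g(u)}-w(0)\abs{g(0)}\,\big|\lesssim\delta^{5/4},
\]
with a constant independent of $y$ and $u$.
\end{lem}

\begin{proof}
We may assume that $\delta>0$. Let $z$ be a regular lift of $(\omega,x)$ with $\ell(z)\leq\ell_0$. For $u\in J$, set $p=(u,g_x(u))=\psi_z(t)$ and $q=(u,g_y(u))$. Let $p_j$, $q_j$, $y_j$ be the images of $p$, $q$, $y$ under $f^j_\omega$, and let
\[
e_j=Df^j_\omega(\psi_z'(t))=\pm e^{c_j(z)}\,\psi'_{F^jz}(\pm e^{c_j(z)}t).
\]
Since $\abs t\leq t_0$, we have $e^{c_j(z)}\abs t\leq1/(4\ell(F^jz))$. Proposition~\ref{pro:pesin}(3), applied to $z$ and to a lift of $(\omega,y)$, gives $\dist(p_j,x_j)\leq1/(2\ell(F^jz))$ and
\begin{equation}\label{eq:decay}
\norm{e_j}+\dist(q_j,y_j)\lesssim e^{-(\lambda-\e)j}.
\end{equation}

Let $n$ be the integer part of $\frac{2}{3\lambda}\log\frac1\delta$. We claim that
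\begin{equation}\label{eq:growth}
\dist(p_j,q_j)\lesssim\delta e^{(\lambda+\e)j}\qquad(0\leq j\leq n).
\end{equation}
Indeed $\delta e^{(\lambda+2\e)n}$ tends to $0$ with $\delta$. So for small $\delta$, the bound \eqref{eq:growth} at time $j$ implies $\dist(p_j,q_j)\leq1/(2\ell(F^jz))$. Then $p$ and $q$ belong to $B_{j+1}(z)$, and Proposition~\ref{pro:pesin}(4) gives \eqref{eq:growth} at time $j+1$ with the same constant.

Now consider the areas
\[
\Delta_j(u)=\abs{e_j\wedge\exp_{p_j}^{-1}(q_j)}.
\]
At time $0$ we have $\Delta_0(u)=w(u)\abs{g(u)}+O(\delta^2)$. Next, the vector $\exp_{p_{j+1}}^{-1}(q_{j+1})$ differs from $Df_j(\exp_{p_j}^{-1}(q_j))$ by $O(\dist(p_j,q_j)^2)$, and $Df_j$ preserves areas. By \eqref{eq:decay} and \eqref{eq:growth},
\[
\abs{\Delta_n(u)-\Delta_0(u)}\lesssim\sum_{j<n}\norm{e_j}\dist(p_j,q_j)^2\lesssim\delta^2e^{(\lambda+3\e)n}\leq\delta^{5/4}.
\]

It remains to see that $\Delta_n$ is almost constant. As $u$ ranges over $J$, the bounded vector $\psi'_{F^nz}(\pm e^{c_n(z)}t)$ varies in $TM$ by at most a constant times $\ell(F^nz)e^{c_n(z)}\lesssim e^{-(\lambda-2\e)n}$. By \eqref{eq:decay}, the point $q_n$ varies by $O(e^{-(\lambda-\e)n})$. The quantity $e^{-c_n(z)}\Delta_n$ is a fixed Lipschitz function of this vector and this point. Hence
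\[
\abs{\Delta_n(u)-\Delta_n(0)}\lesssim e^{c_n(z)}e^{-(\lambda-2\e)n}\lesssim e^{-(2\lambda-3\e)n}\lesssim\delta^{5/4}.\qedhere
\]
\end{proof}

\begin{cor}\label{cor:harnack}
For $y\in\Lambda_\omega$ close to $x$, we have $\abs{g'}\lesssim\abs g$ at every point of $J$. If $\delta>0$, then $g$ does not vanish, and $g(u)/g(0)=w(0)/w(u)+O(\delta^{1/4})$ on $J$.
\end{cor}

\begin{proof}
Assume that $\delta$ is positive and small. Since $w$ is bounded above and below, the lemma shows that $\abs g\gtrsim\delta$ everywhere on $J$. So $g$ has constant sign, and the last assertion follows. The function $\phi=wg-w(0)g(0)$ is $O(\delta^{5/4})$ and is bounded in $C^5(J)$. By the Landau--Kolmogorov interpolation inequality,
\[
\norm{\phi'}_\infty\lesssim\norm\phi_\infty+\norm\phi_\infty^{4/5}\,\Vert\phi^{(5)}\Vert_\infty^{1/5}\lesssim\delta .
\]
Therefore $\abs{g'}=\abs{\phi'-w'g}/w\lesssim\delta\lesssim\abs g$.
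\end{proof}

\subsection{From directions to manifolds}
By the \textbf{stable germ} of $(\omega,x)$ we mean the germ at $x$ of the arc $\psi_{\omega,x}((-r,r))$, for small $r$.

\begin{pro}\label{pro:germs}
Assume that $\mu$ is not invariant and that its stable directions are non-random. Then for $\nu^\N\times\nu^\N\times\mu$-almost every $(\omega,\omega',x)$, the stable germs of $(\omega,x)$ and $(\omega',x)$ coincide.
\end{pro}

\begin{proof}
Let $E$ be the stable line field. Fix a Pesin set $\Lambda$, and a sequence $\omega$ such that $E^s(\omega,\cdot)=E$ almost everywhere. Let $B$ be the set of regular points $(\omega',y)$ such that
\[
y\in\Lambda_\omega\quad\text{and}\quad E^s(\omega',y)=E^s(\omega,y).
\]
It has full measure in $S^\N\times\Lambda_\omega$. By Proposition~\ref{pro:accumulation}, for almost every $(\omega',x)\in B$ there are points $y_i=\psi_{\omega',x}(t_i)$ with $(\omega',y_i)\in B$, $t_i\neq0$ and $t_i\to0$.

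Use the coordinates and the functions $g_y$ attached to $(\omega,x)\in\Lambda$. The stable germ of $(\omega',x)$ is the graph of an analytic function $k$ with $k(0)=g_x(0)$. We have $y_i=(u_i,k(u_i))$ with $u_i\neq0$ and $u_i\to0$. By Proposition~\ref{pro:pesin}(2), the tangent line to this graph at $y_i$ is $E^s(\omega',y_i)=E^s(\omega,y_i)$. So the graphs of $k$ and $g_{y_i}$ are tangent at $y_i$, and Corollary~\ref{cor:harnack} yields
\[
\abs{(k-g_x)'(u_i)}\lesssim\abs{(k-g_x)(u_i)}.
\]
If the analytic function $k-g_x$ were not identically zero, its logarithmic derivative would have a pole at $0$, contradicting this estimate. So $k=g_x$ near $0$. We conclude by letting $\Lambda$ exhaust $X_+$ and applying Fubini's theorem.
\end{proof}

\subsection{From manifolds to parametrizations}

\begin{pro}\label{pro:param}
Assume in addition that $\mu$ gives no mass to analytic arcs. Then for almost every $(\omega,\omega',x)$, there is a sign such that $\psi_{\omega',x}(t)=\psi_{\omega,x}(\pm t)$ for all $t\in\R$.
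\end{pro}

\begin{proof}
Fix a Pesin set $\Lambda$, and a pair $(\omega,\omega')$ whose stable germs agree at $\mu$-almost every point. Let $B\subset M$ be the set of points of $\Lambda_\omega\cap\Lambda_{\omega'}$ where they agree. Almost every $x\in B$ lies in the support of $\mu|_B$. Fix such an $x$.

We use the same coordinates and the same interval $J$ for $(\omega,x)$ and $(\omega',x)$. For $y\in B$ close to $x$, the two functions $g_y$ are analytic on $J$ and agree near one point, so they are equal. The graph of $g_x$ has measure zero, so there are points $y_i\in B$ outside this graph that converge to $x$. Let $w$ and $\widetilde w$ be the functions \eqref{eq:w} associated with $\omega$ and $\omega'$. By Corollary~\ref{cor:harnack},
\[
\frac{w(0)}{w(u)}=\lim_{i\to\infty}\frac{(g_{y_i}-g_x)(u)}{(g_{y_i}-g_x)(0)}=\frac{\widetilde w(0)}{\widetilde w(u)}\qquad(u\in J).
\]
Both parametrizations have unit speed at $x$, so $w(0)=\widetilde w(0)$, and hence $w=\widetilde w$. This says that $\psi_{\omega,x}$ and $\psi_{\omega',x}$ run along the graph of $g_x$ with the same speed at each point. So they agree near $t=0$ up to a change of sign, and then on all of $\R$ by analyticity.
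\end{proof}

\section{Stiffness}\label{sec:stiffness}

\subsection{Proof of Theorem~\ref{thm:B}}
Let $E$ be the stable line field, and set
\[
c(\gamma,x)=\log\norm{D_x\gamma|_{E(x)}}.
\]
This is a cocycle: $c(\gamma'\gamma,x)=c(\gamma',\gamma x)+c(\gamma,x)$. By the theorems of Birkhoff and Oseledets,
\begin{equation}\label{eq:drift}
\sum_f\nu(f)\int c(f,x)\,d\mu(x)=-\lambda .
\end{equation}
If $\mu$ is invariant, then $\chi(\gamma)=\int c(\gamma,x)\,d\mu(x)$ is a homomorphism, and we are done. So we assume that $\mu$ is not invariant and gives no mass to analytic arcs.

By Proposition~\ref{pro:param}, there is a measurable family of analytic immersions $\psi_x\colon\R\to M$ such that $\psi_{\omega,x}(t)=\psi_x(\pm t)$ for almost every $(\omega,x)$. Since $\Gamma$ preserves the class of $\mu$ and is generated by $S$ as a semigroup, Proposition~\ref{pro:pesin}(1) gives an invariant set $M_0$ of full measure on which
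\begin{equation}\label{eq:equiv}
\gamma\circ\psi_x(t)=\psi_{\gamma x}(\pm e^{c(\gamma,x)}t)\qquad(\gamma\in\Gamma,\ t\in\R).
\end{equation}

\smallskip
\noindent\textbf{Step 1.--} \emph{A new gauge.} For $x\in M_0$ and an integer $T\geq1$, let $R_T(x)$ be the largest $R>0$ such that
\[
R\cdot\max_{\abs t\leq R}\norm{\psi_x'(t)}\leq T .
\]
In other words, it is the largest $R$ for which $t\mapsto\psi_x(Rt)$ has speed at most $T$ on $[-1,1]$. The function $R_T$ is measurable, and $0<R_T(x)\leq T$. Since $\psi_x$ is $C^1$ on the whole line, $R_T(x)\to\infty$ as $T\to\infty$. Define the cocycle
\[
b_T(\gamma,x)=c(\gamma,x)+\log R_T(x)-\log R_T(\gamma x).
\]

\smallskip
\noindent\textbf{Step 2.--} \emph{The cocycle $b_T$ is bounded independently of $T$.} Let $e^{K(\gamma)}\geq1$ be a Lipschitz constant for $\gamma$ and $\gamma^{-1}$. The curve $t\mapsto\gamma\circ\psi_x(e^{-K(\gamma)}R_T(x)t)$ has speed at most $T$ on $[-1,1]$. By \eqref{eq:equiv},
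\[
R_T(\gamma x)\geq e^{c(\gamma,x)-K(\gamma)}R_T(x),
\]
that is, $b_T(\gamma,x)\leq K(\gamma)$. Since $b_T(\gamma^{-1},\gamma x)=-b_T(\gamma,x)$, we get
\begin{equation}\label{eq:bounded}
\abs{b_T(\gamma,x)}\leq K(\gamma).
\end{equation}
In particular $\log R_T(x_1)-\log R_T(x)$ is a bounded coboundary on $X$. By \eqref{eq:cob} and \eqref{eq:drift},
\begin{equation}\label{eq:driftT}
\sum_f\nu(f)\int b_T(f,x)\,d\mu(x)=-\lambda\qquad\text{for every }T.
\end{equation}

\smallskip
\noindent\textbf{Step 3.--} \emph{The cocycle $b_T$ is asymptotically constant along stable manifolds.} Let $Y$ be the set of regular points $(\omega,x)$ such that $x\in M_0$ and $\psi_{\omega,x}(t)=\psi_x(\pm t)$. Take $(\omega,x)$ and $(\omega,y)$ in $Y$ with $y\in W(\omega,x)$. By Proposition~\ref{pro:pesin}(2),
\[
\psi_y(t)=\psi_x(\alpha+\beta t)
\]
for some $\alpha\in\R$ and $\beta\neq0$. If $\abs\alpha+\abs\beta R\leq R_T(x)$, then on $[-1,1]$ the curve $t\mapsto\psi_y(Rt)$ has speed at most $\abs\beta R\cdot T/R_T(x)\leq T$. Hence $\abs\beta R_T(y)\geq R_T(x)-\abs\alpha$. Exchanging $x$ and $y$ gives $R_T(x)\geq\abs\beta R_T(y)-\abs\alpha$. Therefore
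\begin{equation}\label{eq:ratio}
\lim_{T\to\infty}\frac{R_T(x)}{R_T(y)}=\abs\beta .
\end{equation}
By \eqref{eq:equiv}, the maps $\psi_{\gamma y}$ and $\psi_{\gamma x}$ also differ by an affine change of parameter, whose slope has modulus $\abs\beta e^{c(\gamma,x)-c(\gamma,y)}$. Applying \eqref{eq:ratio} to both pairs, we find
\[
b_T(\gamma,x)-b_T(\gamma,y)=c(\gamma,x)-c(\gamma,y)+\log\frac{R_T(x)}{R_T(y)}-\log\frac{R_T(\gamma x)}{R_T(\gamma y)}\ \underset{T\to\infty}\longrightarrow\ 0 .
\]

\smallskip
\noindent\textbf{Step 4.--} \emph{Conclusion.} Set $\chi_T(\gamma)=\int b_T(\gamma,x)\,d\mu(x)$. By Steps 2 and 3, Proposition~\ref{pro:averaging} applies to $\varphi_T=b_T(\gamma',\cdot)$ for each $\gamma'\in\Gamma$. The cocycle relation then gives
\[
\chi_T(\gamma'\gamma)-\chi_T(\gamma')-\chi_T(\gamma)=\int\varphi_T\circ\gamma\,d\mu-\int\varphi_T\,d\mu\ \underset{T\to\infty}\longrightarrow\ 0 .
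\]
By \eqref{eq:bounded} and a diagonal extraction, a subsequence of $(\chi_T)$ converges pointwise on $\Gamma$. Its limit $\chi$ is a homomorphism, and $\sum_f\nu(f)\chi(f)=-\lambda$ by \eqref{eq:driftT}.\qed

\subsection{Proof of Theorem~\ref{thm:A}}
Let $\nu$ be centered, and let $\mu$ be an ergodic stationary measure which is not invariant. Then $\mu$ is atomless. By Theorem~\ref{thm:IP} we have $\lambda>0$, and by Theorem~\ref{thm:BRH} the stable directions are non-random. Since $\nu$ is centered, the conclusion of Theorem~\ref{thm:B} cannot hold. So $\mu$ gives positive mass to an analytic arc, and Proposition~\ref{pro:curves} finishes the proof.\qed

\section{Measure rigidity}\label{sec:rigidity}

\subsection{Vanishing exponents}

\begin{pro}\label{pro:zero}
Assume that $\Gamma$ contains a non-Abelian free group, and that some ergodic stationary measure $\mu$ has $\lambda(\mu)=0$. Then $\Gamma$ is not locally discrete.
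\end{pro}

\begin{proof}
Let $G=\langle a,b\rangle\subset\Gamma$ be free of rank $2$, and let $\nu'$ be the uniform measure on $\{a^{\pm1},b^{\pm1}\}$.

\smallskip
\noindent\textbf{Step 1.--} \emph{The exponents also vanish for $\nu'$.} Lift $\mu$ to an ergodic stationary measure $\hat\mu$ on the projectivized tangent bundle $\mathbb PTM$. The three exponents of $\hat\mu$ are zero, so it is invariant by Theorem~\ref{thm:IP}. Let $\hat\mu'$ be an ergodic component of $\hat\mu$ for the action of $G$. It is $G$-invariant, and it is ergodic as a $\nu'$-stationary measure. By invariance and the symmetry of $\nu'$,
\[
\sum_f\nu'(f)\int\log\frac{\norm{Df(v)}}{\norm v}\,d\hat\mu'([v])=0 .
\]
This integral is one of the two opposite $\nu'$-exponents of the projection of $\hat\mu'$ to $M$, so both vanish. We can therefore fix a point $x\in M$ such that $\frac1n\log\norm{D_xf^n_\omega}\to0$ for $(\nu')^\N$-almost every $\omega$.

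\smallskip
\noindent\textbf{Step 2.--} \emph{Two elements close to the identity.} Fix $\theta>0$ with $80\,\theta<\log(2/\sqrt3)$. Let $n$ be large, and put $\delta=e^{-\theta n}$. With probability at least $1/2$, we have $\Vert D_xf^j_\omega\Vert\leq\delta^{-1}$ for all $j\leq n$. Let $Q\subset G$ be the set of the corresponding products $f^n_\omega$. By Kesten's theorem \cite{Ke}, $(\nu')^{*n}$ gives mass at most $(\sqrt3/2)^n$ to each element, so $\#Q\geq\frac12(2/\sqrt3)^n$.

We work in a finite analytic atlas, in which the generators of $G$ extend holomorphically to complex balls of a fixed radius, with bounded second derivatives. Let $g\in Q$. Since area is preserved, the differentials along the orbit of $x$ of all subwords of $g$, and their inverses, have norm $O(\delta^{-2})$. Follow a complex point at distance $r\leq\delta^7$ from $x$. As long as its orbit stays $O(\delta^{-2}r)$-close to that of $x$, it deviates from the linearized orbit by at most
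\[
O\big(n\,\delta^{-2}(\delta^{-2}r)^2\big)\leq\delta^{-7}r^2\leq r .
\]
By induction this holds up to time $n$, and the same argument applies to $g^{-1}$. Thus $g$ and $g^{-1}$ extend holomorphically to the complex balls of radius $\delta^7$ around $x$ and $g(x)$. At distance $r$ from the center, they differ from their affine parts by at most $\delta^{-7}r^2$. Their differentials at the centers have norm $O(\delta^{-1})$.

Divide $Q$ into $O(\delta^{-40})$ classes, so that within a class the points $g(x)$ lie in the same chart and are $\delta^{14}$-close, and the matrices $D_xg$ are $\delta^2$-close. If $g$ and $g_0$ are in the same class, then $\abs{g-g_0}\leq3\delta^{14}$ on the complex ball $B(x,\delta^{12})$. Both maps send this ball into $B(g_0(x),\delta^8)$, where $g_0^{-1}$ is $O(\delta^{-1})$-Lipschitz by the Cauchy estimates. Hence
\[
\abs{g_0^{-1}g-\id}\lesssim\delta^{13}\quad\text{on }B(x,\delta^{12}),
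\]
and likewise for $g^{-1}g_0$.

By the choice of $\theta$, some class has exponentially many elements. Fix $g_0$ in it. The elements $g_0^{-1}g$ have length at most $2n$ in $G$. A commuting subset of a free group lies in a cyclic subgroup, which contains at most $4n+1$ elements of length at most $2n$. So two of these elements, say $\alpha_0$ and $\beta_0$, do not commute. Rescale $B(x,\delta^{12})$ to the unit ball. On it, $\alpha_0^{\pm1}$ and $\beta_0^{\pm1}$ are $s$-close to the identity, where $s=O(\delta)$ is as small as we wish.

\smallskip
\noindent\textbf{Step 3.--} \emph{Iterated commutators}, following \cite{Gh}. Set $\alpha_{j+1}=[\alpha_j,\beta_j]$ and $\beta_{j+1}=[\alpha_j,\beta_j^{-1}]$. Two non-commuting elements of a free group freely generate a subgroup, in which these two commutators do not commute. So $\alpha_j\neq\id$ for all $j$.

Suppose that two maps and their inverses are holomorphic and $\tau$-close to the identity on the ball of radius $r$, and let $0<\sigma<r-4\tau$. By the Cauchy estimates, their commutators are holomorphic and $C\tau^2/\sigma$-close to the identity on the ball of radius $r-\sigma-4\tau$, for an absolute constant $C$. Apply this at step $j$ with $\sigma=2^{-j-3}$ and $\tau=4^{-j}s$. If $s$ is small enough, induction shows that $\alpha_j^{\pm1}$ and $\beta_j^{\pm1}$ are holomorphic and $4^{-j}s$-close to the identity on a ball of radius at least $1/2$. So $\Gamma$ is not locally discrete.
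\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}
The four types are mutually exclusive. If $\mu$ has an atom, it is of type (a). Assume that it is atomless. If $\lambda=0$, it is of type (d) by Theorem~\ref{thm:IP}. If $\lambda>0$ and the stable directions are random, it is of type (c) by Theorem~\ref{thm:BRH}. If they are non-random, Theorem~\ref{thm:B} shows that $\mu$ is not invariant, and it is of type (b) by Theorem~\ref{thm:A}. The last assertion is Proposition~\ref{pro:zero}.\qed

\subsection{Proof of Corollary~\ref{cor:D}}
Suppose that $\nu$ is symmetric and not uniformly expanding. For each $n$, choose a unit vector $v_n$ violating the required inequality. The measures $\frac1n\sum_{j<n}\nu^{*j}*\delta_{[v_n]}$ accumulate on a stationary measure on $\mathbb PTM$ for which the average of $\log(\norm{Df(v)}/\norm v)$ is non-positive. Some ergodic component $\hat\mu$ has the same property. Its projection $\mu$ is ergodic, and $\lambda(\mu)>0$ by Proposition~\ref{pro:zero}.

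By the theorems of Birkhoff and Oseledets, $\hat\mu$-almost every line is equal to $E^s(\omega,x)$ for almost every $\omega$. So the stable directions of $\mu$ are non-random. By Theorem~\ref{thm:B}, $\mu$ is not invariant, and Theorem~\ref{thm:A} provides an invariant family of circles. This is a contradiction.

The other assertions follow from Theorems C and D of Chung \cite{Ch}. The first states that for a uniformly expanding, finitely supported walk by area preserving $C^2$ diffeomorphisms of a closed connected surface, each ergodic stationary measure is finitely supported or is the area. The second states that if the uniform measure on $S$ is uniformly expanding, each orbit is finite or dense. Finally $\area$ is ergodic, because the fixed point set of a non-trivial analytic diffeomorphism has zero area, so that almost every orbit is infinite.\qed

\section{Examples}\label{sec:examples}

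\begin{eg}[Circles occur]
On $\R^2/\Z^2$, consider the time one maps of the Hamiltonians $\sin(2\pi v)\sin(2\pi u)$ and $\sin(2\pi v)\cos(2\pi u)$. They preserve the circle $v=0$, on which they act with north--south dynamics and disjoint sets of fixed points. So they have no common invariant probability measure on this circle. For any $\nu$ on the group they generate, the circle carries a stationary measure, which is not invariant.
\end{eg}

\begin{eg}[The walk must be centered]
Let $L\in\mathsf{SL}_2(\Z)$ be hyperbolic, and let $\tau$ be a minimal translation of $\R^2/\Z^2$ by a vector of the stable eigenline of $L$. Take $\nu$ with support $\{L^{\pm1},\tau^{\pm1}\}$ and $\nu(L)>\nu(L^{-1})$. On the stable eigenline we get an affine random walk which contracts on average. It has an atomless stationary measure $\kappa$, the law of a convergent series depending on the past.

Let $\mu_0$ be an atomless ergodic $L$-invariant measure other than the Haar measure, and let $\mu=\mu_0*\kappa$. This measure is stationary. It is ergodic, because its skew product is a factor of the skew product of $\mu_0$ for the walk by linear parts. It gives no mass to analytic arcs: $\mu_0$ gives no mass to a stable line, and an arc which is not contained in a stable line meets each of them in a countable set.

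Choose $k\neq0$ with $\widehat{\mu_0}(k)\neq0$. Then $\widehat\mu(({}^tL)^nk)\to\widehat{\mu_0}(k)$ as $n\to+\infty$. So $\mu$ is not the Haar measure, and hence it is not $\tau$-invariant.
\end{eg}

\begin{eg}[The maps must be analytic]\label{eg:smooth}
Let $G=\langle a,b\rangle$ be a free group, $\nu$ the uniform measure on $\{a^{\pm1},b^{\pm1}\}$, and $\partial G$ the space of infinite reduced words $\xi=\xi_0\xi_1\cdots$. We let $G$ act on $Z=\partial G\times\{0,1\}^\Z$ as follows. A generator $g$ or its inverse acts on $\xi$ by left multiplication. It shifts the sequence $s\in\{0,1\}^\Z$ to the left if this multiplication cancels $\xi_0$, and to the right otherwise.

Let $\mu$ be the product of the harmonic measure on $\partial G$ and the uniform Bernoulli measure. It is stationary and not invariant. It is ergodic, because the map $(\xi,s)\mapsto\xi_0^{-1}\cdot(\xi,s)$ is a product of two mixing shifts.

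Encode the sequence $((\xi_i,s_i))_{i\geq0}$ by a real number $u$ with decimal digits in $\{1,\dots,8\}$, and the sequence $(s_{-1},s_{-2},\dots)$ by a real number $v$ with decimal digits in $\{1,2\}$. Then $Z$ becomes a Cantor set in the plane, and $\mu$ becomes a product of two atomless measures. In particular $\mu$ gives no mass to $C^1$ curves.

Fixing two digits of $u$ and one digit of $v$ cuts $Z$ into finitely many pieces, whose convex hulls are disjoint rectangles. On each piece, $a$ acts by an affine map with linear part $\mathrm{diag}(10,1/10)^{\pm1}$, and the images of the rectangles are again disjoint. The same holds for $b$. By isotopy extension and Moser's theorem, $a$ and $b$ extend to compactly supported area preserving $C^\infty$ diffeomorphisms of the plane. After rescaling, this action can be inserted in any surface. So Theorem~\ref{thm:A} fails for symmetric walks by $C^\infty$ maps.
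\end{eg}

\end{document}
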